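\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}

\title{Fronts in {\it quasi-periodic} media of any dimension:\\ existence and nonexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study reaction-diffusion equations in $\R^N$ whose coefficients are small quasi-periodic perturbations of constants. We ask whether a front can cross such a medium while staying at bounded distance from a hyperplane.

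If the frequencies of the medium are Diophantine, we prove that bistable, ignition and pushed monostable fronts persist in every dimension and every direction. The proof combines Fourier series, a family of correctors and an implicit function theorem with loss of derivatives.

In the bistable case the Diophantine condition is also necessary. When it fails, a generic small smooth perturbation has no almost planar front, except possibly in two opposite directions, and no uniformly moving front at all. We also obtain the Freidlin--G\"artner formula for weakly heterogeneous Diophantine bistable media.
\end{abstract}

\section{Introduction}

We investigate the propagation of fronts in the equation
\begin{equation}\label{eq}
\partial_tu=\sum_{i,j=1}^Na_{ij}(\Lambda x)\partial_{x_ix_j}u+b(\Lambda x)\cdot\nabla u+F(\Lambda x,u),\qquad t\in\R,\ x\in\R^N,
\end{equation}
where
\[
F(\theta,u)=f(u)+g(\theta,u),\qquad \theta\in\T^n:=(\R/2\pi\Z)^n .
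\]
The unknown $u\in[0,1]$ is a population density or a temperature, and $0$ and $1$ are steady states. The real $n\times N$ matrix $\Lambda$ satisfies $\Lambda^{\top}k\ne0$ for all $k\in\Z^n\setminus\{0\}$. The medium is thus {\it quasi-periodic}, with wave vectors $\Lambda^\top k$. Examples are superpositions of incommensurate periodic patterns, and quasicrystals.

Following \cite{BH12}, an entire solution $0\le u\le1$ is an {\it almost planar front} in the unit direction $e$ if there is a function $X:\R\to\R$ such that, uniformly in $(t,x)$,
\[
u(t,x)\to1\ \text{ as }x\cdot e-X(t)\to-\infty,\qquad u(t,x)\to0\ \text{ as }x\cdot e-X(t)\to+\infty .
\]
We say that the front is {\it uniformly moving} if one can take $X(t)=ct$ for a constant $c$.

\medskip

In periodic media such solutions are provided by pulsating fronts. We refer to \cite{Xin92,BH02} for ignition and monostable reactions, and to \cite{Xin91,DHZ,Duc,GR} for bistable ones. The wish to go beyond periodicity led to the general notions of front of Matano \cite{Mat}, Shen \cite{She}, and Berestycki and Hamel \cite{BH12}.

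Their existence is well understood when the disorder is one-dimensional. This includes perturbed bistable equations \cite{VV}, ignition and bistable equations on the line \cite{NR,MRS,Zla17b}, media that are periodic in the transverse variables \cite{Zla13}, and curvature flows in recurrent channels \cite{LMN}. For almost periodic Fisher-KPP equations on the line or on $\Z$, see \cite{NaRo}, the KAM approach of \cite{LWZZ}, and the recent work \cite{LXZZ}.

Much less is known when $N\ge2$ and the medium is not periodic along the interface. Bistable fronts can pass suitable compact obstacles \cite{BHM}. For ignition reactions and $N\le3$, the reaction zone has bounded width \cite{Zla17a}, and stationary ergodic media have an asymptotic spreading shape \cite{LZ}. These last two results do not keep the interface close to a hyperplane, and Zlato\v s observed that this can fail in disordered media \cite{Zla13,Zla17a}. To our knowledge, it has remained open whether almost planar fronts exist in such multidimensional quasi-periodic media, even for small perturbations of a homogeneous equation. We settle this question for small smooth perturbations.

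\medskip

Our starting point is the method of Alfaro and Peltier \cite{AP}, who construct pulsating fronts for a population structured by space and trait. They regard the profile as a function of a moving variable and a periodic variable. Fourier series reduce the linearized problem to ordinary differential equations, which are solved with estimates uniform in the mode. The speed absorbs the remaining obstruction, and an implicit function theorem concludes.

On $\T^n$ this scheme meets a new obstacle. Formally, a mode of the medium with wave vector $\xi=\Lambda^\top k$ displaces a front of speed $c$ by an amount proportional to
\[
\big(ic\,\xi\cdot e+|\xi'|^2\big)^{-1},\qquad \xi':=\xi-(\xi\cdot e)e .
\]
These denominators accumulate at $0$. Moreover, the medium creates a transverse drift along the interface. This drift is of first order in $\xi'$, so it is not a small perturbation of $|\xi'|^2$.

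We first construct fronts when $\Lambda$ is Diophantine. To this end we add $N-1$ {\it correctors} to the unknowns, which make the drift constant. A constant drift only changes the imaginary part of the denominators. Hence no condition on $e$ is needed and no parameter has to be excluded. Three classical ideas enter here: approximate kernels produced by a symmetry, as in Moser \cite{Mos}; correctors for quasi-periodic operators, as in Kozlov \cite{Koz}; and Newton's method with approximate inverses, as in Zehnder \cite{Zeh}.

We then show that the Diophantine condition cannot be weakened. That proof uses the comparison principle, a counting argument and Baire's theorem.

\section{Main results}

Throughout, $f\in C^\infty([-1,2])$ satisfies $f(0)=f(1)=0$ and $f'(1)<0$. We assume that there is a front $(c_0,U_0)$ with $c_0>0$,
\begin{equation}\label{front0}
U_0''+c_0U_0'+f(U_0)=0,\qquad U_0'<0,\qquad U_0(-\infty)=1,\qquad U_0(+\infty)=0,
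\end{equation}
which is steep, in the sense that
\begin{equation}\label{steep}
c_0^2>4f'(0),\qquad U_0(z)=O(e^{-\nu'z})\ \text{ as $z\to+\infty$, for some }\nu'>c_0/2 .
\end{equation}
This covers bistable reactions with $\int_0^1f>0$, ignition reactions, and pushed monostable fronts. We speak of the {\it bistable case} when $f'(0)<0$.

The symmetric matrix $a$ and the vector $b$ are smooth on $\T^n$, and $g$ belongs to the Fr\'echet space
\[
\mathbb G:=\{g\in C^\infty(\T^n\times[-1,2]):\ g(\cdot,0)=g(\cdot,1)=0\}.
\]
The matrix $\Lambda$ is {\it Diophantine} if there are $\gamma>0$ and an integer $\tau\geq1$ such that
\begin{equation}\label{dioph}
|\Lambda^\top k|\ge\gamma|k|^{-\tau},\qquad\forall k\in\Z^n\setminus\{0\}.
\end{equation}
Lebesgue-almost every matrix is Diophantine.

\begin{thm}[Existence of fronts]\label{thm:exist}
Let $N\ge1$ and assume \eqref{dioph}. There are an integer $r=r(n,\tau)$ and constants $\ep_0,C>0$, depending only on $f$ and $\Lambda$, such that the following holds whenever
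\[
\ep:=\|a-I\|_{C^r}+\|b\|_{C^r}+\|g\|_{C^r}\le\ep_0 .
\]
For every unit vector $e$, there are a speed $c=c(e)>0$ and a profile $U\in C^3(\R\times\T^n)$ such that
\[
u(t,x)=U(x\cdot e-ct,\Lambda x)
\]
solves \eqref{eq}, and
\[
\partial_zU<0,\qquad U(-\infty,\theta)=1,\qquad U(+\infty,\theta)=0\quad\text{uniformly in }\theta.
\]
Moreover $|c-c_0|+\|U-U_0\|_{C^3}\le C\ep^{5/7}$. The same pair $(c,U)$ works when $\Lambda x$ is replaced everywhere by $\theta_0+\Lambda x$, for any $\theta_0\in\T^n$.
\end{thm}

These fronts are uniformly moving. Their profile depends continuously on the medium seen from the interface, as in Matano's definition.

Suppose now that $\Lambda$ is not Diophantine. Then there are $k_j\in\Z^n\setminus\{0\}$ and, after extraction, a unit vector $e_*$ such that
\begin{equation}\label{liouville}
|\Lambda^\top k_j|\le j^{-1}|k_j|^{-j},\qquad \frac{\Lambda^\top k_j}{|\Lambda^\top k_j|}\to e_* .
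\end{equation}

\begin{thm}[Generic nonexistence]\label{thm:non}
Consider the bistable case with $a=I$ and $b=0$, and assume \eqref{liouville}. There is $\ep_1>0$ such that, for $g$ in a residual subset of $\mathcal O:=\{g\in\mathbb G:\|g\|_{C^1}<\ep_1\}$,
\begin{itemize}
\item[(i)] equation \eqref{eq} has no uniformly moving front, in any direction;
\item[(ii)] equation \eqref{eq} has no almost planar front in any direction $e\ne\pm e_*$.
\end{itemize}
\end{thm}

Since a residual subset of $\mathcal O$ is dense in $\mathcal O$, the two theorems give a characterization.

\begin{cor}[The arithmetic condition is sharp]
Consider the bistable case with $a=I$, $b=0$ and $N\ge2$. Equation \eqref{eq} has an almost planar front in every direction, for every $g$ in some neighborhood of $0$ in $\mathbb G$, if and only if $\Lambda$ is Diophantine.
\end{cor}

The fronts also govern the Cauchy problem. In the bistable case, fix $\eta\in(0,\frac14)$ and $\sigma>0$ such that $f'\le-2\sigma$ on $[-\eta,2\eta]\cup[1-2\eta,1+\eta]$. If $\|g\|_{C^1}\le\sigma$, then
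\begin{equation}\label{stable}
\partial_uF\le-\sigma\quad\text{for }u\in[-\eta,2\eta]\cup[1-2\eta,1+\eta].
\end{equation}

\begin{thm}[Spreading]\label{thm:spread}
Consider the bistable case under the conditions of Theorem \ref{thm:exist}, with $\ep_0\le\sigma$. Let $u$ solve \eqref{eq} for $t>0$, with initial datum $0\le u_0\le1$.
\begin{itemize}
\item[(i)] If $u_0\ge1-\eta$ for $x\cdot e\ll-1$ and $u_0\le\eta$ for $x\cdot e\gg1$, there is $K$ such that, for all $t\geq 0$,
\[
U(x\cdot e-ct+K,\Lambda x)-\eta e^{-\sigma t}\le u(t,x)\le U(x\cdot e-ct-K,\Lambda x)+\eta e^{-\sigma t}.
\]
In particular the speed $c(e)$ is unique.
\item[(ii)] Assume that $u_0$ is compactly supported and that $u(t,\cdot)\to1$ locally uniformly. Set
\[
\mathcal W:=\{x\in\R^N:\ x\cdot e\le c(e)\text{ for all unit vectors }e\}.
\]
As $t\to+\infty$, $u(t,tx)\to1$ uniformly on compact subsets of the interior of $\mathcal W$, and $u(t,tx)\to0$ uniformly on closed sets disjoint from $\mathcal W$.
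\end{itemize}
\end{thm}

All these results are perturbative. We make no claim about media of large amplitude or about pulled fronts.

Section \ref{s:prelim} gathers the tools. Theorem \ref{thm:exist} is proved in Section \ref{s:exist} and Theorem \ref{thm:non} in Section \ref{s:non}. Section \ref{s:insights} contains the proof of Theorem \ref{thm:spread} and two examples.

\section{Preliminaries}\label{s:prelim}

\subsection{Function spaces}

Set $\nu:=c_0/2$ and $\rho(z):=1+e^{\nu z}$. For an integer $s\ge0$, let $H^s_\rho$ be the space of functions $w(z)$ with $\rho w\in H^s(\R)$. Let $E^s$ be the space of functions $w(z,\omega)$ with
\[
\|w\|_s:=\|\rho w\|_{H^s(\R\times\T^n)}<\infty .
\]
In terms of the Fourier coefficients $w_k(z)$ with respect to $\omega$,
\begin{equation}\label{norm}
\|w\|_s^2\simeq\sum_{k\in\Z^n}\Big(\|w_k\|_{H^s_\rho}^2+|k|^{2s}\|w_k\|_{H^0_\rho}^2\Big).
\end{equation}
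By \eqref{front0} and \eqref{steep}, the functions $\varphi_0:=-U_0'$ and $U_0(1-U_0)$ belong to every $E^s$. For a function $A=A(\omega)$ we write $|A|_s:=\|A\|_{H^s(\T^n)}$.

Let $d_0$ be the least integer larger than $(n+1)/2$. By Sobolev's embedding, $\|\rho w\|_{C^s}\le C\|w\|_{s+d_0}$, and $\rho w\to0$ as $|z|\to\infty$ when $w\in E^{d_0}$. Leibniz' rule, the chain rule and interpolation give the standard estimates
\begin{align}
\|qw\|_s&\le C\big(\|q\|_{C^0}\|w\|_s+\|q\|_{C^s}\|w\|_0\big),\label{P1}\\
\|Aw\|_s&\le C\big(|A|_s\|w\|_{d_0}+|A|_0\|w\|_{s+d_0}\big),\label{P2}\\
\|G(\cdot,\cdot,v)\|_{C^s}&\le C\|G\|_{C^s}\big(1+\|v\|_{C^s}\big)\qquad\text{if }|v|\le1 .\label{P3}
\end{align}

We shall use the product spaces $\mathcal Y^s:=(E^s)^N\times\R^N$ and $\mathcal Z^s:=(E^s)^N$, whose norms are also denoted $\|\cdot\|_s$. For $K\ge1$, let $P_K$ restrict the full Fourier transform of $\rho w$ to the ball of radius $K$. It acts as the identity on the factor $\R^N$. Then
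\[
\|P_KY\|_{s+m}\le CK^m\|Y\|_s,\qquad\|Y-P_KY\|_s\le CK^{-m}\|Y\|_{s+m}.
\]

\subsection{An implicit function theorem with loss of derivatives}

The next statement is a version of the Nash--Moser theorem with approximate inverse \cite{Zeh}. We prove it because we need uniform constants.

\begin{thm}[Implicit function theorem]\label{thm:IFT}
Fix an integer $d\ge1$, $C_0\ge1$ and $r_0\in(0,1]$. There are $\ep_0,C>0$ such that the following holds for $0<\ep\le\ep_0$. Let $\cH$ be continuous from $\{\|Y\|_d\le r_0\}\subset\mathcal Y^d$ to $\mathcal Z^0$. Assume that, for every $Y\in\bigcap_s\mathcal Y^s$ in this ball, there are linear maps $\cH'(Y)$ and $\cV(Y)$ such that, for $0\le s\le37d$:
\begin{itemize}
\item[(i)] $\|\cH(Y)\|_s\le C_0(\ep+\|Y\|_{s+d})$;
\item[(ii)] $\|\cH'(Y)Z\|_0\le C_0\|Z\|_d$ and, if $\|Y+Z\|_d\le r_0$,
\[
\|\cH(Y+Z)-\cH(Y)-\cH'(Y)Z\|_0\le C_0\|Z\|_d^2;
\]
\item[(iii)] $\|\cV(Y)h\|_s\le C_0(\|h\|_{s+d}+\|Y\|_{s+d}\|h\|_d)$ and, for $h\in\mathcal Z^{2d}$,
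\[
\|\cH'(Y)\cV(Y)h-h\|_0\le C_0\|\cH(Y)\|_d\|h\|_d .
\]
\end{itemize}
Then $\cH(Y)=0$ for some $Y$ with $\|Y\|_d\le C\ep^{5/7}$.
\end{thm}

\begin{proof}
Set $K_0=\ep^{-1/(7d)}$, $K_{j+1}=K_j^{3/2}$, $Y_0=0$ and
\[
h_j=\cH(Y_j),\qquad Z_j=\cV(Y_j)h_j,\qquad Y_{j+1}=Y_j-P_{K_j}Z_j .
\]
We show by induction that
\begin{equation}\label{induc}
\|Y_j\|_d\le r_0,\qquad\|h_j\|_0\le K_j^{-6d},\qquad\|Y_j\|_{38d}\le K_j^{6d}.
\end{equation}
For small $\ep$ this holds at $j=0$, by (i). Assume that it holds up to rank $j$. By (i), $\|h_j\|_{37d}\le CK_j^{6d}$. Interpolation between the indices $0$ and $36d$ gives
\[
\|h_j\|_{2d}\le CK_j^{-16d/3},\qquad\|Y_j\|_{2d}\le CK_j^{d/3}.
\]
From (iii) we then get $\|Z_j\|_d\le CK_j^{-5d}$ and $\|Z_j\|_{36d}\le CK_j^{6d}$. Hence
\[
\|Y_{j+1}\|_d\le C\sum_{i\le j}K_i^{-5d}\le C\ep^{5/7},\qquad\|Y_{j+1}\|_{38d}\le CK_j^{8d}.
\]
Finally, (ii) and (iii) yield
\[
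\|h_{j+1}\|_0\le C\big(\|h_j\|_d^2+\|Z_j-P_{K_j}Z_j\|_d+\|Z_j\|_d^2\big)\le CK_j^{-10d}.
\]
The constants do not depend on $j$, and $K_{j+1}^{6d}=K_j^{9d}$. So \eqref{induc} holds at rank $j+1$ when $\ep$ is small. The sequence $(Y_j)$ converges in $\mathcal Y^d$, and its limit is a zero of $\cH$.
\end{proof}

\subsection{Linear material}

Define
\[
\cL_0:=-\partial_{zz}-c_0\partial_z-f'(U_0),\qquad \pi(h):=\frac{\int_\R h\varphi_0e^{c_0z}dz}{\int_\R\varphi_0^2e^{c_0z}dz}.
\]
The linear form $\pi$ is bounded on $H^0_\rho$. The following lemma goes back to Sattinger \cite{Sat}.

\begin{lem}[Uniform resolvent estimate]\label{lem:res}
Let $\operatorname{Re}\lambda\ge0$ and $h\in H^s_\rho$. There is a unique $W=R(\lambda)h\in H^{s+2}_\rho$ with $\pi(W)=0$ and $(\cL_0+\lambda)W=h-\pi(h)\varphi_0$. Moreover,
\[
\sum_{j=0}^2(1+|\lambda|)^{1-j/2}\|W\|_{H^{s+j}_\rho}\le C_s\|h\|_{H^s_\rho},
\]
where $C_s$ does not depend on $\lambda$.
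\end{lem}

\begin{proof}
The operator $\rho\cL_0\rho^{-1}$ is sectorial on $L^2(\R)$. Its limits at $-\infty$ and $+\infty$ are $-\partial_{zz}-c_0\partial_z-f'(1)$ and $-\partial_{zz}+c_0^2/4-f'(0)$. Their symbols have real parts bounded below by a positive constant. Hence, in the closed left half-plane, the spectrum of $\cL_0$ on $H^0_\rho$ consists of isolated eigenvalues of finite multiplicity \cite[Appendix to Chapter 5]{Hen}.

Multiplication by $e^{\nu z}\le\rho$ sends generalized eigenfunctions of $\cL_0$ to generalized eigenfunctions of the self-adjoint operator $-\partial_{zz}+c_0^2/4-f'(U_0)$ on $L^2(\R)$. The ground state of the latter is $e^{\nu z}\varphi_0>0$, with eigenvalue $0$. Thus $0$ is the only spectral value of $\cL_0$ in the closed left half-plane. It is simple, with spectral projection $h\mapsto\pi(h)\varphi_0$.

By sectoriality, $(1+|\lambda|)R(\lambda)$ and $\cL_0R(\lambda)$ are bounded on $H^0_\rho$, uniformly for $\operatorname{Re}\lambda\ge0$. They commute with $\cL_0^m$, whose domain is $H^{2m}_\rho$. Interpolation gives the estimate for all $s$ and $j$.
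\end{proof}

\subsection{A comparison lemma}

We shall use the sub- and supersolutions of Fife and McLeod \cite{FM} in the following form.

\begin{lem}[Trapping]\label{lem:FM}
Assume \eqref{stable}. Let $W\in C^2(\R\times\T^n)$ satisfy $\partial_zW<0$, $W(-\infty,\cdot)=1$ and $W(+\infty,\cdot)=0$ uniformly, and let $c>0$. Let $0\le u\le1$ solve \eqref{eq} for $t>0$. If $W(x\cdot e-ct,\Lambda x)$ is an entire subsolution and $u(0,x)\ge1-\eta$ for $x\cdot e\le X_0$, then
\[
u(t,x)\ge W(x\cdot e-ct-X_0+K,\Lambda x)-\eta e^{-\sigma t}.
\]
If it is an entire supersolution and $u(0,x)\le\eta$ for $x\cdot e\ge X_0$, then
\[
u(t,x)\le W(x\cdot e-ct-X_0-K,\Lambda x)+\eta e^{-\sigma t}.
\]
The constant $K$ depends only on $W$, $\eta$, $\sigma$ and a bound for $|\partial_uF|$.
\end{lem}

\begin{proof}
Choose $K'$ with $W(K',\cdot)\le\eta$. Set $q=\eta e^{-\sigma t}$, $\zeta=K'+K''(1-e^{-\sigma t})$ and
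\[
\underline u=W(x\cdot e-ct-X_0+\zeta,\Lambda x)-q .
\]
Then $\underline u\le u$ at $t=0$. A constant shift of the first argument of $W$ is a time shift, so the residual of $\underline u$ in \eqref{eq} is at most
\[
\zeta'\partial_zW+\sigma q+F(\Lambda x,W)-F(\Lambda x,W-q).
\]
Where $W\notin[\eta,1-\eta]$, this is nonpositive by \eqref{stable}. Elsewhere $-\partial_zW$ is bounded below by a positive constant, and the residual is nonpositive for large $K''$. The comparison principle gives the first claim with $K=K'+K''$. The second is proved in the same way.
\end{proof}

\section{Construction of fronts}\label{s:exist}

In this section we prove Theorem \ref{thm:exist}. We may assume $\ep>0$. After a rotation, $e$ is the first basis vector. This does not change $\gamma$, $\tau$ or the norm of $\Lambda$, so all constants below are independent of $e$. We set
\[
d_1:=d_0+2,\qquad d_2:=d_1+2\tau,\qquad d:=2d_2+2,\qquad r:=41d .
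\]

\subsection{The profile and its correctors}

Let $\Lambda_1,\dots,\Lambda_N$ be the columns of $\Lambda$ and let $D_j:=\Lambda_j\cdot\nabla_\omega$. On the mode $e^{ik\cdot\omega}$, $D_j$ acts as $i\xi_j$, where $\xi=\Lambda^\top k=(\xi_1,\xi')$. We seek a solution in the form
\begin{equation}\label{ansatz}
u(t,x)=V(z,\omega),\qquad z=x_1-ct,\qquad\omega=\theta_0+\Lambda(ct,x_2,\dots,x_N)^\top,
\end{equation}
so that $\theta_0+\Lambda x=\omega+z\Lambda_1$. From now on $a$, $b$ and $F$ are evaluated at $\omega+z\Lambda_1$. Put
\[
T:=D_1-\partial_z,\qquad\nabla_1:=\partial_z,\qquad\nabla_j:=D_j\ \ (j\ge2),\qquad\cP:=\sum_{i,j}a_{ij}\nabla_i\nabla_j+\sum_ib_i\nabla_i .
\]
Then $\partial_tu=cTV$, and \eqref{ansatz} solves \eqref{eq} as soon as
\[
\cF:=cTV-\cP V-F(\cdot,V)=0 .
\]
Define
\[
\varphi:=TV,\qquad\cL:=cT-\cP-\partial_uF(\cdot,V).
\]
The derivatives of $\cF$ with respect to $V$ and $c$ are $\cL$ and $\varphi$. Since $T$ annihilates every function of $\omega+z\Lambda_1$, we have
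\begin{equation}\label{kernel}
\cL\varphi=T\cF .
\end{equation}

In the rest of this section, sums without an indicated range run over indices in $\{2,\dots,N\}$. For $j\ge 2$ set
\[
\cC_j:=2\sum_{i=1}^Na_{ij}\nabla_i+b_j,\qquad\cP':=\sum a_{il}D_iD_l,\qquad\Delta':=\sum D_i^2 .
\]
For $\alpha=\alpha(\omega)$ and $w=w(z,\omega)$, Leibniz' rule reads
\begin{equation}\label{leibniz}
\cL(\alpha w)=\alpha\cL w+w\,(cD_1-\cP')\alpha-\sum(\cC_jw)D_j\alpha .
\end{equation}
With $w=\varphi$, the last sum is the variable drift mentioned in the introduction. To make it constant we introduce functions $\chi_j(z,\omega)$ and real numbers $\beta_j$, $2\le j\le N$, together with the equations
\[
\cG_j:=\cL\chi_j-\cC_j\varphi-\beta_j\varphi=0 .
\]
Writing $V=U_0+v$, we shall apply Theorem \ref{thm:IFT} to
\[
Y:=(v,\chi_2,\dots,\chi_N,c-c_0,\beta_2,\dots,\beta_N),\qquad\cH(Y):=(\cF,\cG_2,\dots,\cG_N).
\]
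We take $r_0$ so small that $\|Y\|_d\le r_0$ implies $|v|\le1$, $c\ge c_0/2$ and $|\beta|\le1$.

\subsection{An approximate inverse}

\begin{lem}[Solving the linearized equation]\label{lem:inverse}
If $r_0$ and $\ep$ are small enough, then for every $Y\in\bigcap_s\mathcal Y^s$ with $\|Y\|_d\le r_0$ there is a linear map $h\mapsto(w,\dot c)$ such that
\begin{align}
\|w\|_s+|\dot c|&\le C\big(\|h\|_{s+d_2}+\|Y\|_{s+d_2}\|h\|_{d_2}\big),\qquad 0\le s\le39d,\label{tame}\\
\|\cL w+\dot c\,\varphi-h\|_0&\le C\|\cH(Y)\|_{d_2}\|h\|_{d_2},\qquad h\in E^{d_2+2}.\label{error}
\end{align}
\end{lem}

\begin{proof}
{\it Step 1: the small divisors.} Consider the constant coefficient operator
\[
\ell(D):=cD_1+\sum\beta_jD_j-\Delta',\qquad\ell(\xi)=i(c\xi_1+\beta\cdot\xi')+|\xi'|^2 .
\]
Its symbol satisfies
\begin{equation}\label{symbol}
|\xi'|^2\le|\ell(\xi)|,\qquad c|\xi_1|\le|\ell(\xi)|+|\xi'| .
\end{equation}
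Together with \eqref{dioph}, this gives, for $k\ne0$ and uniformly in $c$ and $\beta$,
\begin{equation}\label{divisor}
|\ell(\xi)|\ge C^{-1}\min(1,|\xi|^2)\ge C^{-1}|k|^{-2\tau}.
\end{equation}

{\it Step 2: a first guess.} Given $h$, let $A(\omega):=\pi(h(\cdot,\omega))$ and let $\dot c$ be the mean of $A$. Let $\alpha$ be the solution with zero mean of $\ell(D)\alpha=A-\dot c$. Set
\[
\alpha_j:=D_j(1-\Delta')^{-1}\alpha,\qquad W:=\sum_{k\in\Z^n}\big[R(ic\xi_1+|\xi'|^2)h_k\big](z)\,e^{ik\cdot\omega},
\]
and finally
\begin{equation}\label{guess}
w:=\alpha\varphi+\sum\alpha_j\chi_j+W .
\end{equation}
These functions are real when $h$ is real. The function $W$ solves
\[
(\cL_0+cD_1-\Delta')W=h-A\varphi_0 .
\]
By \eqref{divisor}, \eqref{norm} and Lemma \ref{lem:res}, for $1\le i,l\le N$,
\begin{equation}\label{bounds}
|A|_s+\|W\|_s+\|\nabla_iW\|_s+\|\nabla_i\nabla_lW\|_s\le C\|h\|_s,\qquad|\alpha|_s+|\alpha_j|_s\le C\|h\|_{s+2\tau}.
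\end{equation}

We now apply \eqref{leibniz} to $\alpha\varphi$ and to each $\alpha_j\chi_j$. Using \eqref{kernel} and the definition of $\cG_j$, we obtain the exact identity
\begin{equation}\label{identity}
\cL w+\dot c\,\varphi=h+\cR h+\Big(\alpha\,T\cF+\sum\alpha_j\cG_j\Big).
\end{equation}
Here, with $q:=\partial_uF(\cdot,V)-f'(U_0)$,
\begin{align*}
\cR h:={}&A\,Tv+\varphi\,(\Delta'-\cP')\alpha+\sum(\cC_j\varphi+\beta_j\varphi)(\alpha_j-D_j\alpha)\\
&+\sum\chi_j\,(cD_1-\cP')\alpha_j-\sum(\cC_i\chi_j)D_i\alpha_j\\
&-(c-c_0)\partial_zW-(\cP-\partial_{zz}-\Delta')W-qW .
\end{align*}

{\it Step 3: the operator $\cR$ loses no derivative.} In $\cR h$, the function $\alpha$ appears only through
\[
D_iD_j\alpha,\qquad\alpha_j-D_j\alpha,\qquad D_iD_l\alpha_j,\qquad D_i\alpha_j,\qquad cD_1\alpha_j\qquad(i,j,l\ge2).
\]
The first four are obtained from $\alpha$ by multipliers bounded by $|\xi'|^2\le|\ell(\xi)|$. By \eqref{symbol}, the multiplier of the last one is bounded by
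\[
\frac{(|\ell(\xi)|+|\xi'|)\,|\xi'|}{1+|\xi'|^2}\le2|\ell(\xi)| .
\]
Hence all five have $H^s(\T^n)$ norm at most $C|A|_s$.

In the first two lines of $\cR h$, the function $A$ and these five functions are multiplied by
\[
Tv,\qquad(a_{ij}-\delta_{ij})\varphi,\qquad\cC_j\varphi+\beta_j\varphi,\qquad\chi_j,\qquad a_{il}\chi_j,\qquad\cC_i\chi_j .
\]
Since $\varphi=\varphi_0+Tv$ and $D_j\varphi_0=0$, each factor has $E^s$ norm at most $C(\ep+\|Y\|_{s+2})$. In the third line, the coefficients of $\cP-\partial_{zz}-\Delta'$ have $C^s$ norm at most $C\ep$. Also $\|q\|_{C^s}\le C(\ep+\|v\|_{s+d_0})$ by \eqref{P3}. From \eqref{P1}, \eqref{P2} and \eqref{bounds} we conclude that
\[
\|\cR h\|_s\le C\big[(\ep+\|Y\|_{d_1})\|h\|_s+\|Y\|_{s+d_1}\|h\|_0\big],\qquad0\le s\le40d .
\]
For small $r_0$ and $\ep$ this gives $\|\cR h\|_0\le\frac12\|h\|_0$ and $\|\cR h\|_s\le\frac12\|h\|_s+C\|Y\|_{s+d_1}\|h\|_0$. By induction,
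\[
\|\cR^mh\|_s\le2^{-m}\big(\|h\|_s+Cm\|Y\|_{s+d_1}\|h\|_0\big).
\]
Summing the Neumann series, we find
\begin{equation}\label{neumann}
\|(I+\cR)^{-1}h\|_s\le C\big(\|h\|_s+\|Y\|_{s+d_1}\|h\|_0\big).
\end{equation}

{\it Step 4: conclusion.} We perform Step 2 with $(I+\cR)^{-1}h$ in place of $h$. Estimate \eqref{tame} follows from \eqref{guess}, \eqref{P2}, \eqref{bounds} and \eqref{neumann}. By \eqref{identity},
\[
\cL w+\dot c\,\varphi-h=\alpha\,T\cF+\sum\alpha_j\cG_j .
\]
By \eqref{P2}, the $E^0$ norm of the right-hand side is at most $C|\alpha|_0\|\cH(Y)\|_{d_0+1}$. This proves \eqref{error}.
\end{proof}

\subsection{Checking the assumptions of Theorem \ref{thm:IFT}}

{\it Assumptions (i) and (ii).} By \eqref{front0},
\[
\cF=(c-c_0)\varphi_0+cTv-\cP v-(\cP-\partial_{zz})U_0-g(\cdot,U_0)-v\int_0^1\partial_uF(\cdot,U_0+tv)\,dt .
\]
The function $g(\cdot,U_0)$ is the product of $U_0(1-U_0)$ and a function whose $C^s$ norm is at most $C\ep$. Thus \eqref{P1} and \eqref{P3} give $\|\cF\|_s\le C(\ep+\|Y\|_{s+d_1})$. They give the same bound for each $\cG_j$, which proves (i).

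The derivative of $\cH$ in the direction $Z=(\dot v,\dot\chi,\dot c,\dot\beta)$ is
\[
\cH'(Y)Z=\Big(\cL\dot v+\dot c\,\varphi,\ \big(\cL\dot\chi_j-\dot\beta_j\varphi+\mathcal B_j(\dot v,\dot c)\big)_{j\ge2}\Big),
\]
where
\[
\mathcal B_j(\dot v,\dot c):=\dot c\,T\chi_j-\partial_{uu}F(\cdot,V)\chi_j\dot v-(\cC_j+\beta_j)T\dot v .
\]
The map $\cH$ involves at most two derivatives of $Y$, and $E^d\subset C^3$. So its continuity and (ii) follow from Taylor's formula and \eqref{P1}.

\medskip

{\it Assumption (iii).} The derivative is triangular. Given $h=(h_1,\dots,h_N)$, we apply Lemma \ref{lem:inverse} to $h_1$ and call the result $(\dot v,\dot c)$. For $j\ge2$, we apply it to $h_j-\mathcal B_j(\dot v,\dot c)$ and call the result $(\dot\chi_j,-\dot\beta_j)$. This defines $\cV(Y)h$. By \eqref{P1}, \eqref{P3} and \eqref{tame},
\begin{align*}
\|\mathcal B_j(\dot v,\dot c)\|_s&\le C\big(\|\dot v\|_{s+2}+\|Y\|_{s+d_1}(\|\dot v\|_0+|\dot c|)\big)\\
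&\le C\big(\|h\|_{s+d_2+2}+\|Y\|_{s+d_2+2}\|h\|_{d_2}\big).
\end{align*}
Inserting this in \eqref{tame} and \eqref{error}, and using $d=2d_2+2$ and $\|Y\|_d\le1$, we obtain both inequalities of (iii).

\subsection{Completion of the proof of Theorem \ref{thm:exist}}

Theorem \ref{thm:IFT} provides $Y$ with $\cH(Y)=0$ and $\|Y\|_d\le C\ep^{5/7}$. In particular $V=U_0+v$ is of class $C^3$ and solves $\cF=0$. Also $\rho v$ and $\rho Tv$ tend to $0$ as $|z|\to\infty$, and $\|v\|_{C^3}\le C\ep^{5/7}$.

It remains to prove that $\varphi=\varphi_0+Tv$ is positive. By \eqref{kernel}, $\cL\varphi=0$. Fix $z_0$ and $\sigma_0>0$, depending only on $f$, such that
\[
f'(U_0)\le-2\sigma_0\ \text{ for }z\le-z_0,\qquad f'(U_0)\le c_0^2/4-2\sigma_0\ \text{ for }z\ge z_0 .
\]
For small $\ep$, we have $\varphi>0$ on $\{|z|\le z_0\}$.

On $\{z\le-z_0\}$, the zero order coefficient of $\cL$ is at least $\sigma_0$ and $\varphi(-\infty,\cdot)=0$. At a negative minimum of $\varphi$ we would have $\cL\varphi<0$, so $\varphi\ge0$ there. On $\{z\ge z_0\}$, the function $e^{\nu z}\varphi$ tends to $0$ at $+\infty$. It solves an equation of the same type, with zero order coefficient
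\[
c\nu-a_{11}\nu^2+b_1\nu-\partial_uF\ge\sigma_0 .
\]
Hence $\varphi\ge0$ there too. The parabolic strong maximum principle, applied to $\partial_tu=c\varphi$ for each $\theta_0$, gives $\varphi>0$.

Set $U(z,\theta):=V(z,\theta-z\Lambda_1)$. Then \eqref{ansatz} reads $u=U(x_1-ct,\theta_0+\Lambda x)$, and $\partial_zU=-\varphi<0$. In particular $0<U<1$. This proves Theorem \ref{thm:exist}.\qed

\section{Nonexistence of fronts}\label{s:non}

In this section we prove Theorem \ref{thm:non}, so $a=I$, $b=0$ and $f'(0)<0$. Set $c_1=c_0/2$ and $c_2=2c_0$. We have $-U_0'\ge C^{-1}U_0(1-U_0)$, and $|g|\le C\|g\|_{C^1}u(1-u)$ for $u\in[0,1]$. We can therefore fix $\ep_1\le\sigma$ such that, for every $g\in\mathcal O$, the function $U_0(x\cdot e-c_1t)$ is a subsolution and $U_0(x\cdot e-c_2t)$ is a supersolution. By Schauder estimates, there is $L\ge\max(1,\sigma)$ such that $|\partial_uF|\le L$ and $|\partial_tu|\le L$ for all $g\in\mathcal O$ and all entire solutions $0\le u\le1$.

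For an integer $M\ge1$, we call $(u,e,X)$ an {\it $M$-front} if $0\le u\le1$ is an entire solution such that
\[
u\ge1-\eta\ \text{ for }x\cdot e\le X(t)-M,\qquad u\le\eta\ \text{ for }x\cdot e\ge X(t)+M .
\]
Every almost planar front is an $M$-front for some $M$. Below, constants may depend on $M$ but not on $g\in\mathcal O$.

\subsection{Comparing fronts in two media}

\begin{lem}[Rough bounds]\label{lem:rough}
There is $K_1$ such that every $M$-front satisfies
\begin{equation}\label{position}
c_1s-K_1\le X(t+s)-X(t)\le c_2s+K_1,\qquad t\in\R,\ s\ge0,
\end{equation}
and, for $0<\delta\le\frac12$,
\begin{equation}\label{tails}
u\ge1-\delta\ \text{ for }x\cdot e\le X(t)-K_1|\ln\delta|,\qquad u\le\delta\ \text{ for }x\cdot e\ge X(t)+K_1|\ln\delta| .
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:FM}, there is $K$ such that
\[
U_0(x\cdot e-X(t)-c_1s+K)-\eta e^{-\sigma s}\le u(t+s,x)\le U_0(x\cdot e-X(t)-c_2s-K)+\eta e^{-\sigma s}.
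\]
Evaluating each bound where its $U_0$ term equals $\frac12$ gives \eqref{position}, because $\eta<\frac14$. Next take $s=|\ln\delta|/\sigma$. The exponential convergence of $U_0$ at $\pm\infty$ and \eqref{position} give \eqref{tails} at the arbitrary time $t+s$, after increasing $K_1$.
\end{proof}

By \eqref{position}, every real number is within distance $K_1+1$ of the range of $X$.

\begin{lem}[A better medium gives a faster front]\label{lem:gain}
There are $\kappa,K_2>0$ with the following property. Let $0<\delta\le\frac12$ and $\delta R\ge K_2|\ln\delta|$. Let $(u,e,X)$ and $(\tilde u,\tilde e,\tilde X)$ be $M$-fronts for $g$ and $\tilde g\in\mathcal O$, with $|e-\tilde e|\le1/R$. Assume that
\[
\tilde g(\Lambda x,v)\ge g(\Lambda x,v)+\delta v(1-v)\qquad\text{for }|x-x_0|\le R,\ 0\le v\le1 .
\]
If $|X(t_0)-x_0\cdot e|\le K_1+2$ and $|\tilde X(\tilde t_0)-x_0\cdot\tilde e|\le K_1+2$, then
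\[
\tilde X(\tilde t_0+\kappa R)-\tilde X(\tilde t_0)>X(t_0+\kappa R)-X(t_0).
\]
\end{lem}

\begin{proof}
By translation we may take $x_0=0$ and $t_0=\tilde t_0=0$. Set $\kappa_2=\eta/(4L)$, $\kappa_1=\sigma\kappa_2/L$ and
\[
\underline u(t,x):=u\big((1+\kappa_1\delta)t-T_0,x\big)-\kappa_2\delta,\qquad T_0=K|\ln\delta| .
\]
If $K$ is large enough, \eqref{position} and \eqref{tails} show that each point of $B_R$ satisfies $\tilde u(0,x)\ge1-\kappa_2\delta$ or $u(-T_0,x)\le\kappa_2\delta$. Thus $\underline u\le\tilde u$ in $B_R$ at $t=0$.

At points of $B_R$ where $\underline u\ge0$, the residual of $\underline u$ in the equation of $\tilde u$ is at most
\[
L\kappa_1\delta+F(\Lambda x,\underline u+\kappa_2\delta)-F(\Lambda x,\underline u)-\delta\,\underline u(1-\underline u).
\]
If $\underline u\notin[\eta,1-\eta]$, this is at most $(L\kappa_1-\sigma\kappa_2)\delta=0$ by \eqref{stable}. Otherwise it is at most $(2L\kappa_2-\eta/2)\delta=0$.

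Hence $w:=(\underline u-\tilde u)_+$ is a subsolution of $\partial_tw=\Delta w+Lw$ in $B_R$, with $w\le1$ and $w(0,\cdot)=0$. By comparison,
\[
w(t,x)\le2e^{(L+1)t-R/\sqrt N}\sum_{i=1}^N\cosh x_i .
\]
Put $R'=R/(3\sqrt N)$. Choose $\kappa$ so small that $t_*:=\kappa R$ satisfies $(L+1+4c_2)t_*\le R'$. For large $K_2$ the radius $R$ is large, so $w(t_*,\cdot)\le2Ne^{-R'}\le\eta$ in $B_{R'}$.

For large $K_2$, the time $t_1:=(1+\kappa_1\delta)t_*-T_0$ lies in $[t_*,2t_*]$. By \eqref{position}, the point $y:=(X(t_1)-M)e$ then lies in $B_{R'}$. We get
\[
\tilde u(t_*,y)\ge u(t_1,y)-\kappa_2\delta-\eta\ge1-3\eta>\eta,
\]
so $\tilde X(t_*)>y\cdot\tilde e-M\ge X(t_1)-2M-1$. Using \eqref{position} once more,
\[
\tilde X(t_*)-\tilde X(0)\ge X(t_*)-X(0)+c_1\big(\kappa_1\kappa\,\delta R-K|\ln\delta|\big)-C .
\]
The claim follows for large $K_2$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:non}}

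Let $\mathcal A_M$ be the set of $g\in\mathcal O$ having an $M$-front with $X(t)=ct$ for some $c$. Let $\mathcal A'_M$ be the set of $g\in\mathcal O$ having an $M$-front whose direction satisfies $|e_*-(e_*\cdot e)e|\ge2/M$. It suffices to show that each of these sets is nowhere dense. Suppose that one of them, call it $\mathcal A$, is dense in an open neighborhood of some $g\in\mathcal O$.

{\it Step 1: many nearby media.} Take $j$ large in \eqref{liouville}, and set
\[
k=k_j,\qquad\xi=\Lambda^\top k,\qquad\lambda=|\xi|,\qquad\delta=\lambda^{1-\frac1{4N}},\qquad Q=\lceil\lambda^{-1+\frac1{2N}}\rceil .
\]
For $p\in\{0,\dots,Q\}^N$, define
\[
g_p(\theta,v):=g(\theta,v)+\delta\,v(1-v)\,\Psi_p(k\cdot\theta),\qquad\Psi_p(s):=\sum_{l=1}^Np_l\cos(ls).
\]
We have $\|g_p-g\|_{C^m}\le C_m\lambda^{1/(4N)}|k|^m$. By \eqref{liouville}, this tends to $0$ as $j\to\infty$, for every $m$. So all the $g_p$ lie in the given neighborhood.

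A nonzero $\Psi_p$ has mean zero, hence takes both signs. By homogeneity and compactness, there is $\kappa_0=\kappa_0(N)\in(0,1)$ with the following property. For every $p\in\R^N$ with $|p|\ge1$, there are $s_\pm\in[0,2\pi]$ such that
\begin{equation}\label{signs}
\pm\Psi_p\ge2\kappa_0\quad\text{on }[s_\pm-\kappa_0,s_\pm+\kappa_0].
\end{equation}
By density, choose $\hat g_p\in\mathcal A$ so close to $g_p$ in $C^1$ that $|\hat g_p-g_p|\le\frac12\kappa_0\delta\,v(1-v)$ for $v\in[0,1]$. For each $\hat g_p$, fix a front as in the definition of $\mathcal A$.

{\it Step 2: two fronts with almost the same direction.} There are at least $\lambda^{-N+1/2}$ indices $p$. The unit sphere is covered by $C\lambda^{-N+1}$ sets of diameter $\lambda/(2\pi M)$. So, for large $j$, there are two indices $p\ne\tilde p$ whose fronts $(u,e,X)$ and $(\tilde u,\tilde e,\tilde X)$ satisfy
\[
|e-\tilde e|\le\frac\lambda{2\pi M}.
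\]
Let $s_\pm$ be given by \eqref{signs} for $\tilde p-p$, and set $R=\kappa_0/\lambda$. Recall that $k\cdot\Lambda x=\xi\cdot x$. Hence, if $\xi\cdot x_\pm=s_\pm$, then
\[
\pm(\hat g_{\tilde p}-\hat g_p)(\Lambda x,v)\ge\kappa_0\delta\,v(1-v)\qquad\text{for }|x-x_\pm|\le R,\ 0\le v\le1 .
\]
Also $|e-\tilde e|\le1/R$, and $\kappa_0\delta R=\kappa_0^2\lambda^{-1/(4N)}$ is much larger than $|\ln(\kappa_0\delta)|$. Lemma \ref{lem:gain} therefore applies at $x_+$, with $\kappa_0\delta$ in place of $\delta$. It also applies at $x_-$, with the roles of the two fronts exchanged.

{\it Step 3: contradiction.} If $\mathcal A=\mathcal A_M$, then $X(t)=ct$ and $\tilde X(t)=\tilde ct$. The lemma gives $\tilde c>c$ at $x_+$ and $c>\tilde c$ at $x_-$, which is absurd.

If $\mathcal A=\mathcal A'_M$, then for large $j$ the projection of $\xi$ on $e^\perp$ has length at least $\lambda/M$. We can thus choose $x_\pm\in e^\perp$ with $|x_\pm|\le2\pi M/\lambda$, so that $|x_\pm\cdot\tilde e|\le1$. Take $t_0$ and $\tilde t_0$ with $|X(t_0)|\le K_1+1$ and $|\tilde X(\tilde t_0)|\le K_1+1$. The same times are admissible at both $x_+$ and $x_-$. The lemma then gives two opposite strict inequalities between the same two numbers. This proves Theorem \ref{thm:non}.\qed

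\section{Consequences for spreading, and examples}\label{s:insights}

\subsection{The Cauchy problem}

\begin{proof}[Proof of Theorem \ref{thm:spread}]
Assertion (i) is Lemma \ref{lem:FM} with $W=U$.

We turn to (ii). The set $\mathcal W$ is compact and convex, and it contains $0$ in its interior because $c(e)\ge c_0/2$. Let $S$ be a closed set disjoint from $\mathcal W$. By compactness, there are $\delta>0$ and finitely many directions $e_i$ such that each $x\in S$ satisfies $x\cdot e_i\ge c(e_i)+\delta$ for some $i$. (The directions of the coordinate axes take care of large $|x|$.) The upper bound of Lemma \ref{lem:FM} in these directions gives $u(t,tx)\to0$ uniformly on $S$.

For the lower bound we follow the argument of Rossi \cite{Ros}. Let $S$ be a smooth convex body contained in the interior of $\mathcal W$, with $0$ in its interior. Let $0<\eta'\le\eta$. It is enough to find $m$ such that
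\[
u(t,x)>1-\eta'\qquad\text{for all }t\ge m\text{ and }x\in(t-m)S .
\]
Suppose that this fails for every integer $m$. Let $t_m\geq m$ be the first time of failure, and let $x_m\in(t_m-m)S$ satisfy $u(t_m,x_m)\le1-\eta'$. Since $u\to1$ locally uniformly, $|x_m|\to\infty$. Write $x_m=r_my_m$ with $y_m\in\partial S$ and $r_m\le t_m-m$.

Along a subsequence, $y_m\to y$, $\Lambda x_m\to\theta_0$ in $\T^n$, and $u(t_m+\cdot,x_m+\cdot)\to u_*$ locally uniformly. The limit $u_*$ solves \eqref{eq} with $\Lambda x$ replaced by $\theta_0+\Lambda x$, and $u_*(0,0)\le1-\eta'$. Let $e$ be the outer normal to $S$ at $y$, so that $y\cdot e<c(e)$.

For fixed $s<0$ and large $m$, we have $u(t_m+s,x_m+\cdot)>1-\eta'$ on the set
\[
(r_m+s)S-x_m=(r_m+s)(S-y_m)+sy_m .
\]
These sets eventually contain each point of the half-space $\{x\cdot e<s\,y\cdot e\}$. Hence $u_*(s,\cdot)\ge1-\eta$ on that half-space. Lemma \ref{lem:FM}, started at time $s$ in the translated medium, gives
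\[
u_*(0,0)\ge U\big((c(e)-y\cdot e)s+K,\theta_0\big)-\eta e^{\sigma s}.
\]
The right-hand side tends to $1$ as $s\to-\infty$, a contradiction.
\end{proof}

\subsection{Two examples}

\begin{example}[A quasicrystal]
Let $N=2$ and $\xi_l=(\cos\frac{2\pi l}5,\sin\frac{2\pi l}5)$ for $1\le l\le5$. For $0<a_0<\frac12$, consider
\[
\partial_tu=\Delta u+u(1-u)\Big(u-a_0-\ep\sum_{l=1}^5\cos(\xi_l\cdot x)\Big).
\]
Since $\xi_5=-(\xi_1+\dots+\xi_4)$, we can take for $\Lambda$ the matrix with rows $\xi_1,\dots,\xi_4$. The vector $\Lambda^\top k$ is identified with the algebraic integer $\sum_{l\le4}k_le^{2i\pi l/5}$. For $k\ne0$ its field norm is at least $1$, whence $|\Lambda^\top k|\ge(\sum_l|k_l|)^{-1}$. So $\Lambda$ is Diophantine. For small $|\ep|$, this medium has a uniformly moving front in every direction, and Theorem \ref{thm:spread} describes its invasions.
\end{example}

\begin{example}[A medium without almost planar fronts]
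Let $N=2$ and $\Lambda x=(x_1,\vartheta x_1,x_2,\vartheta x_2)$, with $\vartheta$ irrational. If $\vartheta$ is not a Liouville number, Theorem \ref{thm:exist} applies. If it is, \eqref{liouville} holds both with $e_*$ along the first axis and with $e_*$ along the second. Intersecting the two residual sets of Theorem \ref{thm:non}, we find that a generic small smooth bistable medium with these frequencies has no almost planar front in any direction.
\end{example}

\begin{thebibliography}{99}

\bibitem{AP} M.~Alfaro and G.~Peltier. Populations facing a nonlinear environmental gradient: steady states and pulsating fronts. arXiv:2101.08078, 2021.

\bibitem{BH02} H.~Berestycki and F.~Hamel. Front propagation in periodic excitable media. {\em Comm. Pure Appl. Math.}, 55, 2002.

\bibitem{BH12} H.~Berestycki and F.~Hamel. Generalized transition waves and their properties. {\em Comm. Pure Appl. Math.}, 65, 2012.

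\bibitem{BHM} H.~Berestycki, F.~Hamel and H.~Matano. Bistable traveling waves around an obstacle. {\em Comm. Pure Appl. Math.}, 62, 2009.

\bibitem{DHZ} W.~Ding, F.~Hamel and X.-Q.~Zhao. Bistable pulsating fronts for reaction-diffusion equations in a periodic habitat. {\em Indiana Univ. Math. J.}, 66, 2017.

\bibitem{Duc} A.~Ducrot. A multi-dimensional bistable nonlinear diffusion equation in a periodic medium. {\em Math. Ann.}, 366, 2016.

\bibitem{FM} P.~C.~Fife and J.~B.~McLeod. The approach of solutions of nonlinear diffusion equations to travelling front solutions. {\em Arch. Ration. Mech. Anal.}, 65, 1977.

\bibitem{GR} T.~Giletti and L.~Rossi. Pulsating solutions for multidimensional bistable and multistable equations. {\em Math. Ann.}, 378, 2020.

\bibitem{Hen} D.~Henry. {\em Geometric Theory of Semilinear Parabolic Equations}. Lecture Notes in Math. 840, Springer, 1981.

\bibitem{Koz} S.~M.~Kozlov. Reducibility of quasiperiodic differential operators and averaging. {\em Trudy Moskov. Mat. Obshch.}, 46, 1983.

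\bibitem{LWZZ} X.~Liang, H.~Wang, Q.~Zhou and T.~Zhou. Traveling fronts for Fisher-KPP lattice equations in almost-periodic media. {\em Ann. Inst. H. Poincar\'e C}, 41, 2024.

\bibitem{LXZZ} X.~Liang, L.~Xu, Q.~Zhou and T.~Zhou. An upper bound for the mean speed of transition fronts and unbounded front widths for Fisher--KPP equations in almost periodic media. arXiv:2609.30760, 2026.

\bibitem{LZ} J.~Lin and A.~Zlato\v s. Stochastic homogenization for reaction-diffusion equations. {\em Arch. Ration. Mech. Anal.}, 232, 2019.

\bibitem{LMN} B.~Lou, H.~Matano and K.-I.~Nakamura. Recurrent traveling waves in a two-dimensional saw-toothed cylinder and their average speed. {\em J. Differential Equations}, 255, 2013.

\bibitem{Mat} H.~Matano. Lectures on traveling waves in spatially inhomogeneous media, unpublished; see the accounts in \cite{BH12,She}.

\bibitem{MRS} A.~Mellet, J.-M.~Roquejoffre and Y.~Sire. Generalized fronts for one-dimensional reaction-diffusion equations. {\em Discrete Contin. Dyn. Syst.}, 26, 2010.

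\bibitem{Mos} J.~Moser. A stability theorem for minimal foliations on a torus. {\em Ergodic Theory Dynam. Systems}, 8$^*$, 1988.

\bibitem{NaRo} G.~Nadin and L.~Rossi. Generalized transition fronts for one-dimensional almost periodic Fisher-KPP equations. {\em Arch. Ration. Mech. Anal.}, 223, 2017.

\bibitem{NR} J.~Nolen and L.~Ryzhik. Traveling waves in a one-dimensional heterogeneous medium. {\em Ann. Inst. H. Poincar\'e C}, 26, 2009.

\bibitem{Ros} L.~Rossi. The Freidlin--G\"artner formula for general reaction terms. {\em Adv. Math.}, 317, 2017.

\bibitem{Sat} D.~H.~Sattinger. On the stability of waves of nonlinear parabolic systems. {\em Adv. Math.}, 22, 1976.

\bibitem{She} W.~Shen. Traveling waves in diffusive random media. {\em J. Dynam. Differential Equations}, 16, 2004.

\bibitem{VV} S.~Vakulenko and V.~Volpert. Generalized travelling waves for perturbed monotone reaction-diffusion systems. {\em Nonlinear Anal.}, 46, 2001.

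\bibitem{Xin91} X.~Xin. Existence and stability of traveling waves in periodic media governed by a bistable nonlinearity. {\em J. Dynam. Differential Equations}, 3, 1991.

\bibitem{Xin92} J.~X.~Xin. Existence of planar flame fronts in convective-diffusive periodic media. {\em Arch. Ration. Mech. Anal.}, 121, 1992.

\bibitem{Zeh} E.~Zehnder. Generalized implicit function theorems with applications to some small divisor problems, I. {\em Comm. Pure Appl. Math.}, 28, 1975.

\bibitem{Zla13} A.~Zlato\v s. Generalized traveling waves in disordered media: existence, uniqueness, and stability. {\em Arch. Ration. Mech. Anal.}, 208, 2013.

\bibitem{Zla17a} A.~Zlato\v s. Propagation of reactions in inhomogeneous media. {\em Comm. Pure Appl. Math.}, 70, 2017.

\bibitem{Zla17b} A.~Zlato\v s. Existence and non-existence of transition fronts for bistable and ignition reactions. {\em Ann. Inst. H. Poincar\'e C}, 34, 2017.

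\end{thebibliography}

\end{document}
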